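\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Nonzero exponents without physical measures]
{Nonzero Lyapunov Exponents without Physical Measures
for Surface Diffeomorphisms of Finite Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every finite $r>1$ every closed surface carries a $C^r$
diffeomorphism $f$ whose two Lyapunov exponents exist and do not vanish at
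Lebesgue almost every point, while $f$ has neither an SRB measure nor a
physical measure. Thus Viana's conjecture, which Burguet proved for $C^\infty$
surface diffeomorphisms, fails on surfaces in every finite smoothness class.
The positive exponent in our example equals $R(f)/r$, where $R(f)$ is the
exponential growth rate of $\sup\|Df^n\|$, and by Burguet's theorem no larger
value is possible. We show also that a $C^r$ small perturbation of any
dissipative homoclinic tangency yields an open set in the basin of a periodic
saddle where almost every point has a positive exponent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Chaotic behavior is usually recognized by two features. Nearby orbits diverge
at an exponential rate, and time averages along most orbits settle down to
space averages with respect to an invariant measure. For uniformly hyperbolic
attractors both features are explained by the Sinai--Ruelle--Bowen (SRB)
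measure (see \cite{Yo}), and it is natural to ask whether the first one forces
the second in general. Viana conjectured in \cite{Vi} that it does, namely,
that a smooth map having only nonzero Lyapunov exponents at Lebesgue almost
every point must possess an SRB measure.

In this work $f$ is a $C^r$ diffeomorphism, $r>1$, of a closed connected
Riemannian surface $M$ with area $\Leb$. Its Lyapunov exponents at $x$ are
\begin{equation}\label{1.1}
\chi^+(x)=\lim_{n\to\infty}\frac1n\log\|D_xf^n\|,\qquad
\chi^-(x)=-\lim_{n\to\infty}\frac1n\log\|(D_xf^n)^{-1}\|,
\end{equation}
provided the limits exist, and we set
\begin{equation}\label{1.2}
R(f)=\lim_{n\to\infty}\frac1n\log\sup_{x\in M}\|D_xf^n\|,\qquad
\cE_n(x)=\frac1n\sum_{j=0}^{n-1}\delta_{f^jx}.
\end{equation}
The basin of a probability measure $\mu$ consists of all $x$ such that
$\cE_n(x)\to\mu$ weakly, and $\mu$ is called physical if its basin has positive
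area. An invariant probability measure is called SRB if $\chi^+>0$ almost
everywhere with respect to it and its conditional measures on unstable
manifolds are absolutely continuous. The conjecture can be read with either
notion in its conclusion, and we will deal with both.

Surfaces are the setting where most is known in the positive direction.
Existence of SRB measures under additional regularity and recurrence conditions
was obtained in \cite{CLP} and \cite{BO}. Then Burguet \cite{Bu2} proved, using
Yomdin's theory, that for a $C^r$ surface diffeomorphism almost every point
satisfying
\begin{equation}\label{1.3}
\limsup_{n\to\infty}\frac1n\log\|D_xf^n\|>\frac{R(f)}r
\end{equation}
belongs to the basin of an ergodic SRB measure. For $r=\infty$ the right hand
side vanishes, which yields the conjecture for $C^\infty$ surface
diffeomorphisms. Another proof of existence in this case was given in
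\cite{BCS}. In higher dimensions the conjecture was disproved recently in
\cite{NP}, even for partially hyperbolic systems.

For surfaces and finite $r$ there remains the range of exponents between $0$
and $R(f)/r$. The closest earlier work here is again due to Burguet. In
\cite{Bu1} he constructed a noninvertible $C^r$ interval map with a set of
positive measure where the exponent is positive though the empirical measures
converge to a fixed point. In the arXiv version of \cite{Bu2} he announced a
$C^r$ surface diffeomorphism with $\chi^+=R(f)/r$ on a set of positive area in
the basin of a periodic saddle. We have not found this construction in print.
Such a statement shows that (\ref{1.3}) cannot be relaxed in the assertion about
basins. However, it says nothing about the remaining orbits, it does not
exclude SRB measures, and it provides a physical measure by design.

Our goal is to control almost all orbits. For each $M$ and each finite $r>1$ we
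construct a $C^r$ diffeomorphism such that the limits (\ref{1.1}) exist almost
everywhere and satisfy $\chi^+=R(f)/r>0>\chi^-$, while $\cE_n(x)$ diverges for
almost every $x$ and there is no SRB measure. So the conjecture fails in both
readings, and it fails at the largest exponent not covered by (\ref{1.3}).

The example is a perturbation of a flow with an attracting cycle of saddles, as
in Bowen's example of divergent time averages (see \cite{Ta}). A typical orbit
will be described by a slow variable, the level $m$, and by a fast phase. At
level $m$ it spends a time $T_m$ of order $m^2$ near a saddle with the unstable
exponent $\lambda$, and its phase is expanded by a factor about
$e^{\lambda T_m/r}$. The expansion comes from small rapid oscillations along a
flat tangency. This device goes back to Misiurewicz \cite{Mi}; it was used on
surfaces in \cite{DN} and \cite{Buz} and for exponents in \cite{Bu1}. Domains
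which follow prescribed long passages near saddles were constructed in
\cite{CV} and \cite{KS}.

The main difficulty is that the transition zones between consecutive levels
are spread by the dynamics over all phases. Their images meet the oscillations
at wrong heights and acquire folds there, which could create sinks or other
attractors. We separate the relevant scales so that all folds fall into a trap
where the level increases forever, and then show that the orbits avoiding this
trap form a null set. The folds inside the trap are handled by choosing the
phases of the oscillations at random.

The results are stated in Section \ref{sec2}. The diffeomorphism is constructed
in Section \ref{sec3}, and in Section \ref{sec4} we show that almost all its
orbits are trapped. Section \ref{sec5} contains a general estimate of
derivatives, which we apply in Section \ref{sec6} to our example and in
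Section \ref{sec7} to homoclinic tangencies.

\section{Main results}\label{sec2}

For a noninteger $r$ the class $C^r$ consists of maps whose derivatives of order
$[r]$ are H\"older continuous with the exponent $r-[r]$, where $[\cdot]$ denotes
the integral part. The following is the main result of this paper.

\begin{theorem}\label{thm2.1}
On any closed connected surface $M$ there is a $C^\infty$ flow $\vf^t$ with two
saddles $p_0,p_1$ such that for every $r\in(1,\infty)$ each $C^r$ neighborhood
of $\vf^1$ contains a $C^r$ diffeomorphism $f$ with $R(f)>0$ and the following
properties.

(i) For Lebesgue almost every $x\in M$ the limits (\ref{1.1}) exist and
\begin{equation}\label{2.1}
\chi^+(x)=\frac{R(f)}r,\qquad \chi^-(x)=-R(f)-\frac{R(f)}r.
\end{equation}

(ii) For Lebesgue almost every $x\in M$ the set of limit points of the sequence
$\cE_n(x)$ is the segment
\begin{equation}\label{2.2}
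\big\{t\delta_{p_0}+(1-t)\delta_{p_1}:\ 2/5\le t\le3/5\big\}.
\end{equation}
In particular, $f$ has no physical measure.

(iii) The diffeomorphism $f$ has no SRB measure.
\end{theorem}

The same construction with one saddle gives a version of the example announced
in \cite{Bu2} which holds on a set of full measure.

\begin{theorem}\label{thm2.2}
For any closed connected surface $M$ and any $r\in(1,\infty)$ there is a $C^r$
diffeomorphism $f$ of $M$ with $R(f)>0$ and with a fixed saddle $p_0$ such that
Lebesgue almost every $x\in M$ satisfies (\ref{2.1}) and
$\cE_n(x)\to\delta_{p_0}$, and $f$ has no SRB measure.
\end{theorem}

\begin{remark}\label{rem2.3}
By the result of \cite{Bu2} quoted above, these theorems become false if we
require either $f\in C^\infty$ or $\chi^+>R(f)/r$ on a set of positive area.
On the other hand, applying them with $r'\ge r$ in place of $r$ we obtain $C^r$
examples with any prescribed ratio $\chi^+/R(f)\in(0,1/r]$.
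\end{remark}

Our last result says that locally this behavior occurs near any dissipative
homoclinic tangency. Recall that a saddle $p$ of period $\pi$ is called
dissipative if $|\det D_pf^\pi|<1$. We denote by $\mu_p$ the invariant
probability measure on its orbit.

\begin{theorem}\label{thm2.4}
Let $r\ge2$ be an integer and let $f_0$ be a $C^r$ surface diffeomorphism with a
homoclinic tangency of a dissipative periodic saddle. Then each $C^r$
neighborhood of $f_0$ contains a diffeomorphism $f$ with a periodic saddle $p$
and a nonempty open set $V$ such that $\cE_n(x)\to\mu_p$ for all $x\in V$ and
$\chi^+(x)=\chi^+(p)/r>0$ for Lebesgue almost all $x\in V$.
\end{theorem}

In particular, such diffeomorphisms are dense in every $C^r$ open set in which
dissipative homoclinic tangencies are dense, i.e.\ in the dissipative Newhouse
domains \cite{Ne}. This complements \cite{KLNS}, where open sets of points
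without Lyapunov exponents are obtained densely in the Newhouse domain.

\section{Construction and dynamics of $f$}\label{sec3}

Throughout the paper
\[
c=10^{-2},\qquad b=c^2=10^{-4},\qquad\lambda=-\log b.
\]
The number of saddles in the attracting cycle will be denoted by $q$, so that
$q=2$ for Theorem \ref{thm2.1} and $q=1$ for Theorem \ref{thm2.2}.

We start with the flow. For $i\in\bbZ/q\bbZ$ let $Q_i$ be a copy of the square
$[-1,1]^2$ with coordinates $(u,v)$, center $p_i$ and the vector field
$\lambda u\partial_u-2\lambda v\partial_v$. For each $i$ and $\sigma=\pm1$ let
$E_{i,\sigma}$ be a copy of the strip $[0,4]\times(-\frac12,\frac12)$ with
coordinates $(s,y)$ and the vector field $\partial_s$. Identify the point
$(0,y)$ of $E_{i,\sigma}$ with $(\sigma,\sigma y)\in Q_i$ and its point $(4,y)$
with $(\sigma cy,\sigma)\in Q_{i+1}$. Extending the coordinates $(s,y)$ along
trajectories slightly into the squares, we obtain a smooth surface with a smooth
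vector field around the graph $\Gamma$ formed by the axes of the squares and the
lines $y=0$. A trajectory leaving $E_{i,\sigma}$ at $(4,w)$, $w\ne0$, crosses
$Q_{i+1}$ in time $\tau$ and enters $E_{i+1,\sigma\sgn w}$ at $(0,y')$, where
\begin{equation}\label{3.1}
\tau=-\lambda^{-1}\log(c|w|),\qquad y'=\sgn(w)\,c^2w^2.
\end{equation}
Hence nearby trajectories spiral to $\Gamma$ along $q+2$ cycles of strips, two
of them with $y>0$ and $q$ of them with $y<0$. Closing one turn of a spiral by a
transversal segment and perturbing it we get a smooth closed transversal for
each cycle. These curves bound a compact neighborhood $\cN$ of $\Gamma$, and the
field points inward along $\partial\cN$. The identifications respect the
orientations $du\wedge dv$ and $ds\wedge dy$, and the Euler characteristic of
$\Gamma$ is $-q$, so $\cN$ is a sphere with $q+2$ holes.

Fill in $q+1$ holes with discs and the last one with $M$ minus an open disc.
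The resulting surface is diffeomorphic to $M$. On each attached piece take a
Morse function which has no critical points on the boundary, attains there its
minimum identically, and has no interior local minima. Extend our field by its
negative gradient. After a time change near the new zeros, which are sources and
saddles, their eigenvalues are less than $\lambda$ in absolute value. This is the
flow $\vf^t$. Its trajectories which never enter $\cN$ converge to these zeros
and form a null set. Fix $y_*>0$ so that in each strip the rectangle
$[0,4]\times[-y_*,y_*]$ lies in the interior of $\cN$.

Next, we define the function which will split the saddle connections. Let $m_0$
be a large integer. It will be increased several times, always independently of
the phases $\theta_m$ introduced below. For $m\ge m_0$ set
\begin{equation}\label{3.2}
T_m=\Big[\frac{m^2}4\big(5+(-1)^m\sin\log\log m\big)\Big],\qquad
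\nu_m=e^{\lambda T_m/r}.
\end{equation}
Then $m^2\le T_m\le\frac32m^2$, and so
\begin{equation}\label{3.3}
b^{2m^2-3}\le b^{T_i+i+3}\quad\mbox{whenever}\quad m\ge m_0,\ \
m_0\le i\le m+1.
\end{equation}
Put $a_m=10^{-3}b^m$, $\ell_m=b^{2m+3}$ and $I=[c,c^{-1})$. We partition
$I\setminus\{1\}$ into plateaus $P_m$ and gaps $G_m$, $m\ge m_0$, by
\begin{gather*}
P_{m_0}=\{\xi\in I:|\xi-1|\ge a_{m_0}\},\qquad
G_m=\{\xi:a_m-\ell_m<|\xi-1|<a_m\},\\
P_m=\{\xi:a_m\le|\xi-1|\le a_{m-1}-\ell_{m-1}\}\quad\mbox{for }m>m_0.
\end{gather*}
Observe that
\begin{equation}\label{3.4}
P_m\supset\{\xi:10^{-3}b^m\le|\xi-1|\le9b^m\}\quad\mbox{for }m>m_0.
\end{equation}
Fix $C^\infty$ functions $h,\rho:\bbR\to[0,1]$ with the following properties.
The function $h$ equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and $h'$
is nondecreasing on $[0,\frac12]$ and nonincreasing on $[\frac12,1]$. The
function $\rho$ equals $1$ on $[\frac14,\frac74]$ and is supported in
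$(\frac18,2)$. Set $\gamma_m=b^{T_m}(1+b^{m+1})$, and let $\iota(\xi)$ equal $1$
for $\xi<1$ and $0$ for $\xi>1$. Define $\bar\gamma$ on $I$ by
$\bar\gamma(1)=0$, by $\bar\gamma=b^{\iota}\gamma_m$ on $P_m$, and by
\[
\bar\gamma(\xi)=b^{\iota(\xi)}\gamma_m^{1-h(t)}\gamma_{m+1}^{h(t)},\qquad
t=\frac{a_m-|\xi-1|}{\ell_m},\qquad\mbox{for }\xi\in G_m.
\]
Given a sequence $\theta=(\theta_m)$ of points of $\bbR/2\pi\bbZ$, put
\begin{equation}\label{3.5}
\omega_m(\xi)=\tfrac12\,\rho\big(b^{-m}(\xi-1)\big)\sin(\nu_m\xi+\theta_m)
\quad\mbox{for }m>m_0,
\end{equation}
$\omega_{m_0}=0$, and
$\gamma=\bar\gamma+\sum_{m>m_0}b^{T_m+m+1}\omega_m$. By (\ref{3.4}) the support
of $\omega_m$ lies in $P_m\cap(1,\infty)$. Thus $\gamma=\bar\gamma$ on the gaps,
$\gamma>0$ on $I\setminus\{1\}$, and
\begin{equation}\label{3.6}
\gamma=b^{T_m+\iota}\big(1+b^{m+1}(1+\omega_m)\big),\quad
|\omega_m|\le\tfrac12\qquad\mbox{on }P_m.
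\end{equation}
Extend $\gamma$ to $(0,\infty)$ by the rule $\gamma(b\xi)=b\gamma(\xi)$. Because
of the factor $b^\iota$ the extension is locally constant near the endpoints of
$I$. The function
\[
g(s)=\frac{\gamma(\xi)}{c\,\xi},\qquad\xi=b^{1-s},
\]
has period $1$, and $0\le g\le\delta$ where $\delta=2b^{m_0^2-1}$.

\begin{lemma}\label{lem3.1}
The function $g$ is $C^r$, it vanishes at the integers together with its
derivatives of order at most $[r]$, and $\|g\|_{C^r}\to0$ as $m_0\to\infty$
uniformly in $\theta$.
\end{lemma}
\begin{proof}
It suffices to check the corresponding properties of $\gamma$ on $I$. We have
$|\log\gamma_{m+1}-\log\gamma_m|=O(m^2)$, so the $j$-th derivative of
$\bar\gamma$ on $P_m\cup G_m$ is bounded by $C_jb^{m^2}(m^2/\ell_m)^j$. For each
$j\ge0$ this tends to zero as $m\to\infty$. Hence $\bar\gamma$ is $C^\infty$ and
flat at $1$, and each of its $C^j$ norms tends to zero as $m_0\to\infty$.

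Since $\nu_m\ge b^{-m}$ when $m_0$ is large, $|\omega_m^{(j)}|\le C_j\nu_m^j$
for all $j$, and by interpolation $\|\omega_m\|_{C^r}\le C\nu_m^r=Cb^{-T_m}$. So
the $m$-th term of the series defining $\gamma$ has $C^r$ norm at most
$Cb^{m+1}$. Each term vanishes near $1$, and the assertion follows.
\end{proof}

Let $\beta$ be a $C^\infty$ function with values in $[0,1]$ which is supported in
$(-y_*,y_*)$ and equals $1$ on $[-y_*/2,y_*/2]$. Define $\Psi:M\to M$ by
\[
\Psi(s,y)=(s,\,y+\beta(y)g(s))\quad\mbox{for }2\le s\le3
\]
in each strip, and as the identity elsewhere. Finally, set
\begin{equation}\label{3.7}
f=\Psi\circ\vf^1.
\end{equation}
By Lemma \ref{lem3.1}, for $m_0$ large $f$ is a $C^r$ diffeomorphism which is as
$C^r$ close to $\vf^1$ as we wish. We assume also that $|g'|\le1$,
$\delta\le\frac14$ and $\delta^2\le y_*/2$. Clearly, $f(\cN)\subset\cN$, and an
orbit of $f$ coincides with an orbit of $\vf^1$ until it enters $\cN$.

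Let $\Sigma$ be the union over all strips of the sets
$\{\frac12\le s<\frac32\}$, and let $\Sigma_0=\Sigma\cap\{|y|\le\delta^2\}$. On
$\Sigma$ we will use the coordinates
\[
\xi=b^{1-s}\in I,\qquad Y=c\,\xi y.
\]
The formulas below are the same in all strips, so we suppress the index of the
strip.

\begin{lemma}\label{lem3.2}
(i) Every orbit of $f$ either converges to a zero of the vector field or visits
$\Sigma_0$ infinitely often. The orbits of the first kind form a null set.

(ii) Let $z=(\xi,Y)\in\Sigma_0$ and $W=Y+\gamma(\xi)\ne0$, and let $k$ be the
integer such that $b^{-k}|W|\in I$. Then $z$ first returns to $\Sigma$ at time
$k+4$, at the point $F(z)=(\xi',Y')\in\Sigma_0$ given by
\begin{equation}\label{3.8}
\xi'=b^{-k}|W|,\qquad Y'=\sgn(W)\,c\,b^{2k}(\xi')^3\xi^{-2}.
\end{equation}

(iii) If $z\in E_{i,\sigma}$ in (ii), then $F(z)\in E_{i+1,\pm1}$, and the number
of iterates between $z$ and $F(z)$ lying outside a given neighborhood of
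$p_{i+1}$ is bounded by a constant depending only on this neighborhood.
\end{lemma}
\begin{proof}
An orbit in $\cN$ which does not converge to some $p_i$ reaches $\Sigma$. The
orbit of $(s,y)\in\Sigma\cap\cN$ has exactly one point in the part $2\le s<3$ of
the same strip, and there $y$ is replaced by $w=y+\beta(y)g(s)$. If $w=0$ the
orbit converges to a saddle. Otherwise, by (\ref{3.1}), it returns to $\Sigma$ at
a time $n$ and a point $(s',y')$ with
\begin{equation}\label{3.9}
s'=s+n-4+\lambda^{-1}\log(c|w|),\qquad y'=\sgn(w)\,c^2w^2.
\end{equation}
Thus $|y'|\le2c^2(y^2+\delta^2)\le\frac12|y|+\frac14\delta^2$. It follows that
the successive returns eventually fall in $\Sigma_0$, and that a return from
$\Sigma_0$ is again in $\Sigma_0$. The stable manifolds of the saddles $p_i$ are
immersed curves, which gives (i).

On $\Sigma_0$ we have $\beta=1$, and so $W=c\xi w$. With $k=n-4$ the first
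equality in (\ref{3.9}) reads $\xi'=b^{-k}|W|$, and the second one gives
$Y'=c\xi'y'=\sgn(W)\,c\,\xi'W^2\xi^{-2}$. This proves (ii). The assertion (iii)
is clear since $f$ is linear in the squares.
\end{proof}

The trap mentioned in the Introduction is the set $U=\bigcup_{m\ge m_0}U_m$, where
\[
U_m=\{(\xi,Y)\in\Sigma_0:\ \xi\in P_m,\ |Y|\le b^{T_m+m+3}\}.
\]
It does not depend on $\theta$. On $\Sigma_0$ we have
$|Y|\le\delta^2\le b^{2m_0^2-3}$, and so by (\ref{3.3}),
\begin{equation}\label{3.10}
U_{m_0}=\{(\xi,Y)\in\Sigma_0:\ \xi\in P_{m_0}\}.
\end{equation}

\begin{lemma}\label{lem3.3}
If $z=(\xi,Y)\in U_m$, then $k=T_m+\iota(\xi)$, $F(z)\in U_{m+1}$ and
$\xi'-1\in[\frac14b^{m+1},\frac74b^{m+1}]$.
\end{lemma}
\begin{proof}
For $k=T_m+\iota(\xi)$ the formula (\ref{3.6}) gives
\[
b^{-k}W=1+b^{m+1}(1+\omega_m(\xi))+b^{-k}Y,\qquad|b^{-k}Y|\le b^{m+2}.
\]
This yields the value of $k$ and the bounds on $\xi'$, and so $\xi'\in P_{m+1}$
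by (\ref{3.4}). Since $\xi\ge c$, we obtain from (\ref{3.8}) that
$|Y'|\le2c^{-1}b^{2k}\le b^{2m^2-3}$, and it remains to apply (\ref{3.3}).
\end{proof}

\section{Almost all orbits are trapped}\label{sec4}

Set $J=I\setminus P_{m_0}$. This is an open interval centered at $1$ of radius
less than $10^{-7}$. We call a point $\xi\in G_m$ steep if
$|(\log\gamma)'(\xi)|\ge b^{-m}$. By the choice of $h$ the steep points of $G_m$
form two intervals $S_m^-$ and $S_m^+$, possibly empty, on the two sides of $1$.
On each of them $(\log\gamma)'$ has a constant sign. At all other points $\gamma$
behaves as on a plateau.

\begin{lemma}\label{lem4.1}
If $\xi\in J\setminus\{1\}$ is not steep, then there are integers $m\ge m_0$ and
$k\ge m^2$ and a number $\omega\in[-\frac12,\frac12]$ such that
\begin{equation}\label{4.1}
\gamma(\xi)=b^k\big(1+b^{m+1}(1+\omega)\big).
\end{equation}
\end{lemma}
\begin{proof}
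On the plateaus this is (\ref{3.6}). Let $\xi\in G_j$. The monotonicity of $h'$
implies that $h\le h'$ on $[0,\frac12]$ and $1-h\le h'$ on $[\frac12,1]$. Hence,
for $m=j$ or $m=j+1$,
\[
\big|\log\gamma(\xi)-\log(b^{\iota(\xi)}\gamma_m)\big|
\le\ell_j|(\log\gamma)'(\xi)|\le b^{j+3}\le b^{m+2}.
\]
This gives (\ref{4.1}) with $k=T_m+\iota(\xi)$ and $|\omega|\le3b$.
\end{proof}

The following result is the crucial step in the proof of Theorems \ref{thm2.1}
and \ref{thm2.2}.

\begin{proposition}\label{prop4.2}
For every $\theta$ the orbit of Lebesgue almost every point of $M$ enters $U$.
\end{proposition}
\begin{proof}
Let $\cB$ be the Borel set of points $z_0\in\Sigma_0$ such that all iterates
$z_n=F^n(z_0)=(\xi_n,Y_n)$, $n\ge0$, are defined, lie outside $U$ and satisfy
$\xi_n\ne1$. The set $\{\xi=1\}$ is null, and $f^{\pm1}$ preserve null sets. So
by Lemma \ref{lem3.2}(i) it suffices to show that $\Leb(\cB)=0$.

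Let $z_0\in\cB$. By (\ref{3.10}) all $\xi_n$ belong to $J$. Denote by $\ve_n$ and
$k_n$ the sign of $W$ and the integer $k$ for the transition from $z_{n-1}$ to
$z_n$. Then by (\ref{3.8}), for all $n\ge1$,
\begin{equation}\label{4.2}
\gamma(\xi_n)=\ve_{n+1}b^{k_{n+1}}\xi_{n+1}
-\ve_n\,c\,b^{2k_n}\xi_n^3\xi_{n-1}^{-2}.
\end{equation}
The number $b^{k_{n+1}}$ is an even power of $100$, while $cb^{2k_n}$ is an odd
one. Therefore their ratio
\[
\zeta_n=\frac{b^{k_{n+1}}}{c\,b^{2k_n}}
\]
is either at least $100$ or at most $1/100$, and one of the two terms in
(\ref{4.2}) dominates. The dominant term enters with the plus sign since
$\gamma(\xi_n)>0$. It follows that
\begin{equation}\label{4.3}
0.98\le\frac{\ve_{n+1}b^{k_{n+1}}x_3-\ve_n\,c\,b^{2k_n}x_2^3x_1^{-2}}
{\max(b^{k_{n+1}},\,c\,b^{2k_n})}\le1.02
\quad\mbox{for all }x_1,x_2,x_3\in J.
\end{equation}

First, we claim that $\xi_n$ is steep for every $n\ge1$. Indeed, otherwise
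(\ref{4.1}) holds for $\xi=\xi_n$, and so $\gamma(\xi_n)/b^k\in[1,1.01]$.
Comparing this with (\ref{4.2}) and (\ref{4.3}) we see that the maximum in
(\ref{4.3}) equals the even power $b^k$ of $100$. Hence $k_{n+1}=k$ and
$\ve_{n+1}=1$, and with $j=2k_n-k$ the equality (\ref{4.2}) becomes
\[
\xi_{n+1}-1=b^{m+1}(1+\omega)+\ve_n\,c\,b^j\xi_n^3\xi_{n-1}^{-2}.
\]
If $j\ge m+1$, then $b^{-m-1}|\xi_{n+1}-1|\in[0.48,1.52]$. If $j\le m$, then
$b^{-j}|\xi_{n+1}-1|\in[0.009,0.011]$. In both cases
\[
10^{-3}b^i\le|\xi_{n+1}-1|\le9b^i,\qquad\mbox{where }i=\min(j,m+1).
\]
Since $\xi_{n+1}\in J$ we have $i>m_0$, and so $\xi_{n+1}\in P_i$ by (\ref{3.4}).
Moreover, by (\ref{3.8}) and (\ref{3.3}),
$|Y_{n+1}|\le b^{2k}\le b^{2m^2}\le b^{T_i+i+3}$. Thus $z_{n+1}\in U_i$, which
contradicts the choice of $z_0$ and proves the claim.

Next, fix $\xi_0$, $\ve_1$ and $k_1$, and let $Z$ be the set of values taken by
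$\xi_1$ on the points of $\cB$ with these data. We will show that $Z$ has zero
length. To each such point and each $n\ge1$ assign the letter $\alpha_n$
consisting of the interval $S_{m_n}^\pm$ which contains $\xi_n$ and of the pair
$(\ve_{n+1},k_{n+1})$. Give this letter the weight
\[
d_n=4b^{m_n}\min(1,\zeta_n)<1.
\]
Consider two such points with the same letters $\alpha_1,\dots,\alpha_N$, and let
$\Delta_n$ be the distance between their coordinates $\xi_n$, so that
$\Delta_0=0$. For $1\le n\le N$ the logarithm $H_n(x_1,x_2,x_3)$ of the numerator
in (\ref{4.3}) is the same function for both points. By (\ref{4.3}) it is smooth
on the cube $J^3$ and satisfies there
\[
|\partial_1H_n|\le3,\qquad|\partial_2H_n|\le4,\qquad
|\partial_3H_n|\le2\min(1,\zeta_n).
\]
Both values of $\xi_n$ lie in the same steep interval. So taking logarithms in
(\ref{4.2}) and applying the mean value theorem to each side we obtain
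\begin{equation}\label{4.4}
b^{-m_n}\Delta_n\le3\Delta_{n-1}+4\Delta_n+2\min(1,\zeta_n)\Delta_{n+1}.
\end{equation}
If $\Delta_{n-1}\le\Delta_n$, then (\ref{4.4}) and $b^{-m_n}\ge14$ yield
$\Delta_n\le d_n\Delta_{n+1}\le\Delta_{n+1}$. By induction this holds for all
$n\le N$, whence
\begin{equation}\label{4.5}
\Delta_1\le d_1d_2\cdots d_N.
\end{equation}

It remains to sum the weights. Suppose that $(\ve_n,k_n)$ is given. For each
value $m$ of $m_n$ there are two intervals $S_m^\pm$ and two signs $\ve_{n+1}$.
The values of $k_{n+1}$ with $\zeta_n<1$ contribute to the sum of
$\min(1,\zeta_n)$ at most $100^{-1}+100^{-3}+\cdots<1$. If $\zeta_n>1$, then by
(\ref{4.2}) and (\ref{4.3}) the number $b^{k_{n+1}}$ is within a factor $2$ of
$\gamma(\xi_n)$. On $G_m$ we have
$b^{\frac32(m+1)^2+1}\le\gamma\le2b^{m^2}$, and so there are at most $2m^2$ such
values of $k_{n+1}$. Hence the sum of $d_n$ over all letters which can follow a
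given word $\alpha_1\dots\alpha_{n-1}$ does not exceed
\[
\sum_{m\ge m_0}16\,b^m(2m^2+1)\le\frac12.
\]
Together with (\ref{4.5}) this shows that for every $N$ the set $Z$ is covered by
countably many intervals of total length at most $2^{-N}$. So $Z$ is a null set.

For fixed $\xi_0,\ve_1,k_1$ the coordinate
$\xi_1=\ve_1b^{-k_1}(Y_0+\gamma(\xi_0))$ is a nonconstant affine function of
$Y_0$, and there are countably many pairs $(\ve_1,k_1)$. Thus $\cB$ meets each
line $\xi=\xi_0$ in a set of zero length, and $\Leb(\cB)=0$ by the Fubini
theorem.
\end{proof}

\section{Lyapunov exponents: preliminaries}\label{sec5}

Inside the trap the derivative is large except near the critical points of the
oscillations. An orbit meets the $m$-th oscillation only once, and its position
at this moment does not depend on $\theta_m$. This allows us to avoid any
estimates of distortion. We state the argument in a form which will serve also
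in Section \ref{sec7}. The sequences $\theta$ are endowed with the product of
uniform distributions on $\bbR/2\pi\bbZ$.

\begin{lemma}\label{lem5.1}
Let $\kappa,C>0$, and for $m\ge m_1$ let $m^2\le T_m\le2m^2$ and
$\nu_m=e^{\kappa T_m}$. Let $K_m\subset\bbR^2$ be Borel sets which do not depend
on $\theta$. Suppose that $F_m:K_m\to K_{m+1}$, $(\xi,\eta)\mapsto(\xi',\eta')$,
are restrictions of $C^1$ local diffeomorphisms, that $F_m$ depends continuously
on $\theta_m$ and does not depend on the other phases, and that its differential
satisfies
\begin{equation}\label{5.1}
|d\xi'-\Lambda_md\xi|\le C(|d\xi|+|d\eta|),\qquad
|d\eta'|\le\tfrac14(|d\xi'|+|d\xi|+|d\eta|),
\end{equation}
where $\Lambda_m=\frac12b^{m+1}\nu_m\cos(\nu_m\xi+\theta_m)$. Then for almost
every $\theta$, every $l\ge m_1$ and Lebesgue almost every $z\in K_l$,
\begin{equation}\label{5.2}
\log\|D_z(F_{m-1}\circ\cdots\circ F_l)\|=\kappa\sum_{j=l}^{m-1}T_j+O(m^2)
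\quad\mbox{as }m\to\infty.
\end{equation}
\end{lemma}
\begin{proof}
Fix $l$ and $z\in K_l$. The point
$(\xi_m,\eta_m)=F_{m-1}\circ\cdots\circ F_l(z)$ is determined by
$\theta_l,\dots,\theta_{m-1}$. Hence the probability that
$|\cos(\nu_m\xi_m+\theta_m)|<m^{-2}$ is at most $m^{-2}$. By the Borel--Cantelli
lemma this happens almost surely only for finitely many $m$. By the Fubini
theorem the same is true for almost every $\theta$, every $l$ and almost every
$z\in K_l$. For such $\theta$ and $z$, along the orbit of $z$ and for all large
$m$,
\begin{equation}\label{5.3}
\log|\Lambda_m|=\kappa T_m+O(m),\qquad|\Lambda_m|\ge2C+1.
\end{equation}

We use the norm $\max(|d\xi|,|d\eta|)$. By (\ref{5.1}),
$\|DF_m\|\le|\Lambda_m|+2C+2$. On the other hand, if $|d\eta|\le|d\xi|$ and
(\ref{5.3}) holds, then
\[
|d\xi'|\ge(|\Lambda_m|-2C)|d\xi|\ge|d\xi|\quad\mbox{and}\quad
|d\eta'|\le\tfrac34|d\xi'|.
\]
So from some moment on the cone $|d\eta|\le|d\xi|$ is preserved, and its vectors
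are expanded at the $m$-th step at least by the factor $|\Lambda_m|-2C$. The
finitely many initial factors are invertible, so they change the logarithm of the
norm by a bounded amount. Now (\ref{5.2}) follows from (\ref{5.3}).
\end{proof}

\section{Exponents and averages: proof of Theorems \ref{thm2.1} and
\ref{thm2.2}}\label{sec6}

We begin with the invariant measures of $f$.

\begin{lemma}\label{lem6.1}
For every $\theta$ we have $R(f)=\lambda$. If an ergodic invariant probability
measure $\mu$ is not the unit mass at a zero of the vector field, then
$\chi^++\chi^-<0$ $\mu$-almost everywhere.
\end{lemma}
\begin{proof}
Let $\mu$ be such a measure. By Lemma \ref{lem3.2}(i), $\mu$-almost every orbit
visits $\Sigma_0$ infinitely often, and so it does this with the frequency
$\mu(\Sigma_0)>0$. On $\Sigma_0$ we use the coordinates $(s,y)$ and the norm
$\max(|ds|,|dy|)$, which is uniformly equivalent to the Riemannian one. By
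(\ref{3.9}), with $w=y+g(s)$, the derivative of $f^{k+4}$ at a point of
$\Sigma_0$ is given by
\[
ds'=ds+\frac{dw}{\lambda w},\qquad dy'=2c^2|w|\,dw,\qquad dw=dy+g'(s)\,ds.
\]
Its determinant equals $2c^2|w|<\frac12$, which yields $\chi^++\chi^-<0$. Since
$|g'|\le1$, $|w|\le\frac12$ and $\lambda>4$, its norm is at most $1/|w|$. Further,
$b^k=c\xi|w|/\xi'\le|w|/c$, and so $1/|w|\le b^{-k-4}=e^{\lambda(k+4)}$.
Multiplying these bounds along successive returns we obtain $\chi^+\le\lambda$
$\mu$-almost everywhere.

At the saddles $p_i$ we have $\chi^+=\lambda$, and at the other zeros
$\chi^+<\lambda$. For any $C^1$ map of a compact manifold $R(f)$ equals the
supremum of the top exponents of its ergodic measures (see \cite{Sc}), and so
$R(f)=\lambda$.
\end{proof}

Now we pass to typical orbits. For $m>m_0$ set
\[
K_m=\{(\xi,Y)\in U_m:\ \xi-1\in[\tfrac14b^m,\tfrac74b^m]\},
\]
and use on $K_m$ the coordinates $\xi$ and $\eta=b^{-T_m}Y$. By Lemma
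\ref{lem3.3} the map $F_m=f^{T_m+4}$ takes $K_m$ into $K_{m+1}$, and by
(\ref{3.6}) and (\ref{3.8}) it has the form
\[
\xi'=1+b^{m+1}(1+\omega_m(\xi))+\eta,\qquad
\eta'=c\,b^{2T_m-T_{m+1}}(\xi')^3\xi^{-2}.
\]
On $K_m$ we have $b^{m+1}\omega_m'=\Lambda_m$. Also $2T_m\ge T_{m+1}$, and so
$|d\eta'|\le4c(|d\xi'|+|d\xi|)$. Thus (\ref{5.1}) holds with $C=1$, and Lemma
\ref{lem5.1} applies with $\kappa=\lambda/r$. Fix any $\theta$ for which its
conclusion is true. By Proposition \ref{prop4.2} and Lemma \ref{lem3.3}, almost
every $x\in M$ has an iterate $z$ which belongs to some $K_l$ and satisfies
(\ref{5.2}). The exponents and the limit points of the empirical measures are the
same for $x$ and for $z$, so it suffices to study $z$.

The orbit of $z$ visits $K_m$ at the time
\[
t_m=\sum_{j=l}^{m-1}(T_j+4),
\]
which is of order $m^3$. Let $t_m\le n<t_{m+1}$. Then $n-t_m=O(m^2)$, and passing
from the coordinates $(\xi,\eta)$ on $K_m$ to the Riemannian metric changes norms
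by a factor $e^{O(m^2)}$. Hence by (\ref{5.2}),
\begin{equation}\label{6.1}
\log\|D_zf^n\|=\frac\lambda r\,n+O(n^{2/3}).
\end{equation}
Up to the time $n$ the orbit makes only $O(n^{1/3})$ returns to $\Sigma_0$. So by
Lemma \ref{lem3.2}(iii) all limit points of $\cE_n(z)$ are carried by the saddles
$p_i$. The function $\log|\det Df|$ is continuous and equals $-\lambda$ at these
saddles, whence $n^{-1}\log|\det D_zf^n|\to-\lambda$. For an invertible
$2\times2$ matrix $A$ we have $\|A^{-1}\|=\|A\|/|\det A|$. Together with
(\ref{6.1}) and Lemma \ref{lem6.1} this proves (\ref{2.1}).

If $q=1$, we have also shown that $\cE_n(z)\to\delta_{p_0}$. If $q=2$, then by
Lemma \ref{lem3.2}(iii) the passages from $K_j$ to $K_{j+1}$ with even $j$ take
place near one of the saddles, and those with odd $j$ near the other one. Put
$s_m=\sin\log\log m$. For each $\ve>0$ we have $s_j-s_m\to0$ as $m\to\infty$
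uniformly in $j\in[\ve m,m]$. Therefore, by (\ref{3.2}),
\[
\sum_{\substack{l\le j<m\\ j\ \mathrm{even}}}T_j=\frac{5+s_m}{24}\,m^3+o(m^3),
\qquad
\sum_{\substack{l\le j<m\\ j\ \mathrm{odd}}}T_j=\frac{5-s_m}{24}\,m^3+o(m^3).
\]
So for $t_m\le n<t_{m+1}$ the measure $\cE_n(z)$ is asymptotically the
combination of the unit masses at the two saddles with the weights
$\frac12\pm\frac1{10}s_m$. The limit points of $s_m$ fill the interval $[-1,1]$,
and we arrive at (\ref{2.2}). In particular, every basin has zero area.

Finally, suppose that $f$ has an SRB measure $\mu$. It has no atoms, so by Lemma
\ref{lem6.1} applied to its ergodic components, $\chi^+>0>\chi^-$ $\mu$-almost
everywhere. By the theorem of Pugh and Shub \cite{PS}, an SRB measure without zero
exponents of a $C^r$ diffeomorphism, $r>1$, is a finite or countable convex
combination of ergodic physical measures. But we have seen that a physical
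measure of $f$ must be carried by the saddles $p_i$. Hence $\mu$ has an atom,
which is a contradiction. This completes the proof of Theorems \ref{thm2.1} and
\ref{thm2.2}.\qed

\section{Extensions: homoclinic tangencies}\label{sec7}

In this section we prove Theorem \ref{thm2.4}. We rely on the following theorem
of Gonchenko, Turaev and Shilnikov \cite{GTS} (see also \cite{Ka}). For any
integers $r\ge2$ and $k\ge1$, a $C^r$ surface diffeomorphism with a homoclinic
tangency of a dissipative periodic saddle can be $C^r$ approximated by $C^\infty$
diffeomorphisms having a dissipative periodic saddle with a homoclinic tangency
of order at least $k$.

Take such an approximation with $k=r+1$, and let $p$ be its saddle. A $C^r$ small
$C^\infty$ perturbation supported near one point of the tangency orbit makes the
stable and unstable manifolds coincide along an arc. By a much smaller
perturbation near $p$ we make the multipliers of $p$ nonresonant. This moves
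compact pieces of the invariant manifolds arbitrarily little, so the arc can be
restored by one more small perturbation away from $p$. By Sternberg's theorem
\cite{St} the period map of the resulting $C^\infty$ diffeomorphism $f_1$ is
smoothly linearizable near $p$.

Let $\Pi$ be twice the period of $p$. Choosing points of the tangency orbit close
to $p$ and rescaling the axes, we obtain coordinates $(u,v)$ centered at $p$ such
that
\[
f_1^\Pi(u,v)=(Au,Bv)\quad\mbox{on }[-2,2]^2,\qquad0<B<1<A,\quad AB<1,
\]
the point $o=(1,0)$ lies inside an arc of tangency, and $f_1^{n_0}(o)=(0,1)$ for
some $n_0>0$. Near $o$ the map $\Phi=f_1^{n_0}$ sends the $u$-axis into the
$v$-axis, and so
\[
\Phi(u,v)=\big(v\,\Phi_1(u,v),\ \Phi_2(u,v)\big)
\]
with smooth functions $\Phi_1$ and $\Phi_2$. Let $\Omega$ be the closure of the
$f_1$-orbit of $o$. The point $o$ is isolated in $\Omega$. Fix a small
neighborhood $O$ of $o$ whose closure misses $\Omega\setminus\{o\}$, and a
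$C^\infty$ function $\psi$ supported in $O$ and equal to $1$ near $o$.

Now set $T_m=m^2$ and $\nu_m=A^{T_m/r}$, define $\omega_m$ by the formula in
(\ref{3.5}), and put
\[
\tilde\gamma(u)=\sum_{m\ge m_1}A^{-T_m}
\Big((1+b^{m+1})\,\rho\big(b^{-m}(u-1)\big)+b^{m+1}\omega_m(u)\Big).
\]
The terms of this series have disjoint supports. As in Lemma \ref{lem3.1}, the
$C^r$ norm of the $m$-th term is $O(A^{-m^2}b^{-rm}+b^m)$, and so
$\|\tilde\gamma\|_{C^r}\to0$ as $m_1\to\infty$ uniformly in $\theta$. Define
$\tilde\Psi$ by
\[
\Phi\circ\tilde\Psi(u,v)=\Phi(u,v)+\big(\psi(u,v)\tilde\gamma(u),\,0\big)
\quad\mbox{on }O
\]
and as the identity elsewhere. For large $m_1$ the map $f=f_1\circ\tilde\Psi$ is a
$C^r$ diffeomorphism as close to $f_1$ as we wish, and it coincides with $f_1$
near the orbit of $p$.

For $m\ge m_1$ use the coordinates $\xi=u$ and $\eta=A^{T_m}v$ on the rectangle
\[
K_m=\{\xi-1\in[\tfrac14b^m,\tfrac74b^m],\ |\eta|\le b^{2m}\}.
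\]
For $z=(\xi,\eta)\in K_m$ we have
$\Phi\circ\tilde\Psi(z)=(A^{-T_m}\xi',\Phi_2(z))$, and the image of this point
under $f_1^{\Pi T_m}$ has the coordinates $(\xi',\eta')$ at the level $m+1$, where
\begin{equation}\label{7.1}
\xi'=1+b^{m+1}(1+\omega_m(\xi))+\eta\,\Phi_1(z),\qquad
\eta'=(AB)^{m^2}A^{2m+1}\Phi_2(z).
\end{equation}
If $m_1$ is large, all the intermediate iterates stay close to
$\Omega\setminus\{o\}$, and so outside $O$. Hence (\ref{7.1}) describes the map
$F_m=f^{n_0+\Pi T_m}$ on $K_m$. The factor $(AB)^{m^2}A^{2m+1}$ decays faster than
any exponential in $m$, while $\Phi_1$, $\Phi_2$ and their first derivatives in
$(\xi,\eta)$ are bounded uniformly in $m$. It follows that for large $m_1$ we have
$F_m(K_m)\subset K_{m+1}$ and (\ref{5.1}) holds with a constant $C$ independent of
$m$.

Thus Lemma \ref{lem5.1} applies with $\kappa=r^{-1}\log A$. Fix $\theta$ for which
its conclusion is true, and let $V$ be the interior of $K_{m_1}$. Each orbit
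starting in $V$ makes $O(n^{1/3})$ returns to $O$ up to the time $n$, and between
two returns it spends a bounded time outside any given neighborhood of the orbit
of $p$. Hence $\cE_n(x)\to\mu_p$ for all $x\in V$. The visit to $K_m$ occurs at
the time $\Pi\sum_{m_1\le j<m}T_j+O(m)$. So in the same way as in (\ref{6.1}) we
derive from (\ref{5.2}) that for almost every $x\in V$,
\[
\chi^+(x)=\frac{\log A}{\Pi r}=\frac{\chi^+(p)}r,
\]
which completes the proof of Theorem \ref{thm2.4}.\qed

\end{document}
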